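# Counterexamples to the Selberg conjecture for thin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a convex cocompact subgroup of $\mathrm{SL}_2(\mathbb Z)$ with critical exponent $\delta$. The analogue of Selberg's eigenvalue conjecture suggested by the work of Jakobson and Naud predicts that congruence covers of large prime level acquire no new resonances at a fixed distance to the right of $\Re s=\delta/2$. We show that this is false. If $w$ is a large even integer and $n$ is large in terms of $w$, then for the group generated by
$$\begin{pmatrix}1+a^2&a\\a&1\end{pmatrix}\qquad(a=w,2w,\dots,nw),$$
every such cover has a new real resonance $s>\delta/2+1/(6w)$. We also exhibit a thin subgroup of a Bianchi group whose congruence covers have new $L^2$-eigenvalues below the tempered spectrum. The proof combines localized test vectors in finite Weil representations with a variational criterion for real resonances.

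## 1. Introduction

### 1.1. Congruence covers of thin groups

Let $\Gamma$ be a finitely generated non-elementary subgroup of $\mathrm{SL}_2(\mathbb Z)$ whose nontrivial elements are all hyperbolic. We call such a group *convex cocompact*. The surface $X:=\Gamma\backslash\mathbb H^2$ has infinite area. We denote by $\delta$ the critical exponent of $\Gamma$, which is the Hausdorff dimension of its limit set.

The resolvent $(\Delta-s(1-s))^{-1}$ continues meromorphically to $s\in\mathbb C$, and its poles are the *resonances* of $X$ (see [Bo]). They lie in $\Re s\le\delta$. Those with $\Re s>1/2$ correspond to the eigenvalues below $1/4$.

For a prime $p$, let $\Gamma(p)$ be the kernel of $\Gamma\to\mathrm{SL}_2(\mathbb F_p)$, and set $X(p):=\Gamma(p)\backslash\mathbb H^2$. As usual, a resonance of $X(p)$ is called *new* if its multiplicity for $X(p)$ exceeds its multiplicity for $X$.

### 1.2. The critical line

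For the modular group, $\delta=1$, and Selberg's conjecture [Se] says that congruence covers have no new spectral parameters with $\Re s>1/2$. In infinite area, Jakobson and Naud put forward $\Re s=\delta/2$ as the critical line, both at high frequency [JN1] and in congruence covers [JN2]. We record the resulting analogue of Selberg's conjecture in a weak form.

**Conjecture 1.1.** *Let $\Gamma\le\mathrm{SL}_2(\mathbb Z)$ be convex cocompact, and let $\Omega$ be a compact subset of $\{\Re s>\delta/2\}$. For all sufficiently large primes $p$, the surface $X(p)$ has no new resonances in $\Omega$.*

The corresponding statement for random covers is a theorem of Calderón–Magee–Naud [CMN].

### 1.3. Main results

For an even integer $w\ge4$ and an integer $n\ge2$, let $\Gamma_{w,n}$ be the group generated by
$$\gamma_a:=\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}1&0\\a&1\end{pmatrix}=\begin{pmatrix}1+a^2&a\\a&1\end{pmatrix}\qquad(a=w,2w,\dots,nw).$$

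**Theorem 1.2.** *Let $w$ be a sufficiently large even integer, and let $n$ be sufficiently large in terms of $w$. Then $\Gamma=\Gamma_{w,n}$ is convex cocompact, with*
$$\delta\le\frac12+\frac1{w-3}.$$
*For every sufficiently large prime $p$, the surface $X(p)$ has a new real resonance*
$$s_p>\frac14+\frac7{10w}.$$
*Its multiplicity for $X(p)$ exceeds that for $X$ by at least $(p+1)/2$.*

**Corollary 1.3.** *Conjecture 1.1 is false. Every finite index subgroup of $\mathrm{SL}_2(\mathbb Z)$ contains a group for which its conclusion fails at all but finitely many primes.*

*Proof.* For $w\ge48$, the theorem gives $\delta/2+1/(6w)<s_p\le\delta$. A finite index subgroup contains both elementary matrices with off-diagonal entry $w$ once $w$ is sufficiently divisible. It then contains $\Gamma_{w,n}$. ∎

In dimension three, the same test vectors produce $L^2$-eigenvalues. The tempered spectrum of the Laplacian on $\mathbb H^3$ is $[1,\infty)$, and Selberg's conjecture for congruence subgroups of Bianchi groups predicts no eigenvalues in $(0,1)$.

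**Theorem 1.4.** *Let $\mathcal O:=\mathbb Z[e^{2\pi i/3}]$, and let $\Gamma\le\mathrm{SL}_2(\mathcal O)$ be generated by the upper and lower unipotent matrices with off-diagonal entry in $2\mathcal O$. Then $\Gamma$ is geometrically finite, of infinite covolume, with critical exponent $\delta>3/2$.*

*Fix $s\in(1,\delta-1/2)$. For every sufficiently large rational prime $p$, the quotient $\Gamma(p)\backslash\mathbb H^3$ has an $L^2$-eigenfunction, orthogonal to all pullbacks from $\Gamma\backslash\mathbb H^3$, with eigenvalue less than $s(2-s)<1$.*

*Remark 1.5.* The lower bound in Theorem 1.2 is smaller than $1/2$. We therefore do not decide whether the surfaces $X(p)$ can have new $L^2$-eigenvalues below $1/4$ for infinitely many $p$. Our results also have no bearing on the high-frequency conjecture of [JN1], or on Selberg's conjecture for lattices.

### 1.4. Related results

Gamburd [Ga] showed that if $\delta>5/6$ and $p$ is large, then there are no new resonances with $\Re s>5/6$. Bourgain–Gamburd–Sarnak [BGS] obtained a uniform spectral gap whenever $\delta>1/2$. Oh–Winter [OW] obtained a uniform resonance-free strip for every convex cocompact $\Gamma$. Calderón–Magee [CM] gave an explicit gap for $\delta>4/5$. Jakobson–Naud [JN2] proved a power-saving density estimate in each half-plane $\Re s\ge\sigma>\delta/2$. For random covers, the optimal result of [CMN] was preceded by the bound $3\delta/4$ of Magee–Naud [MN].

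Our resonances come from theta functions. The closest precedent known to us is due to Kubota [Ku]. His theta functions give the exceptional eigenvalue $3/4$ for non-congruence subgroups of finite index in Bianchi groups, and Theorem 1.4 is an infinite volume counterpart. The classical theta function has weight $1/2$, so it gives no such scalar eigenfunction in dimension two. Reciprocity laws have also been used to refute local-global conjectures for thin orbits [HKRS, RS], although we do not use those results.

### 1.5. Proof sketch

This subsection is informal.

**1.5.1. Test vectors.** The Weil representation of $\mathrm{SL}_2(\mathbb F_p)$ quantizes the linear action of $\mathrm{SL}_2(\mathbb Z)$ on a torus [HB]. The whole group fixes the origin of that torus. As $p\to\infty$, vectors localized there transform by the Weil representation on $L^2(\mathbb R)$. The even part of that representation is not tempered: its matrix coefficients decay like $e^{-r/4}$ at distance $r$.

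**1.5.2. Shifting the exponent.** Let $m$ be a conformal distribution on the limit set, of dimension $t$, twisted by the theta multiplier. Then $e^{i\pi x\xi^2}\,dm(x)$ is a conformal distribution of dimension $t-1/4$ with values in the real Weil representation. It is square-integrable in $\xi$ when $t-1/4>\delta/2$. For our groups, the twist costs only a factor $\cos(\pi/4)$, so that
$$\delta\approx\frac12+\frac1w,\qquad t\approx\frac12+\frac1{\sqrt2\,w}.$$
The required inequality thus comes down to $1/\sqrt2>1/2$.

**1.5.3. From test vectors to resonances.** At level $p$, this construction gives only approximate eigenvectors of a non-normal transfer operator. In general these need not lie near true eigenvectors. For real $s$, however, our transfer operator is the product of a self-adjoint operator and a self-adjoint involution, and a Schur complement converts the problem into a variational one. The symmetry is akin to that of the Gauss operator [Ba, MR]. The Schur complement plays the role of the Bethe Hessian in the theory of non-backtracking walks [SKZ].

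### 1.6. Organization

§2 collects notation and preliminaries. The argument is organized around Theorem 3.1, which provides a test vector over $\mathbb R$. In §4, we deduce Theorem 1.2 from it. We prove Theorem 3.1 in §5, apart from a lifting result established in §6. Theorem 1.4 is proved in §7, which may be read directly after §2.4.

## 2. General preliminaries

### 2.1. Notation

Inner products are linear in the first variable, and $e(x):=e^{2\pi ix}$. Through §6, the integer $w$ is even and sufficiently large, $n\ge2$, and
$$A:=\{0,w,\dots,nw\},\qquad\Gamma:=\Gamma_{w,n},\qquad\delta_0:=\frac12+\frac1{w-3},\qquad t_0:=\frac12+\frac7{10w}.$$
We note that
$$2t_0-\delta_0>1/2.\tag{2.1}$$
Implied constants are absolute unless we say otherwise.

### 2.2. The groups

For $a\in A$, set
$$\sigma_a(z):=a-\frac1{z-a},\qquad D_a:=\{z\in\mathbb C:|z-a|<1\}.$$
The involution $\sigma_a$ exchanges the interior and exterior of $D_a$, and these discs have disjoint closures. By ping-pong, the group $W$ generated by the $\sigma_a$ is the free product of the groups $\langle\sigma_a\rangle$. Moreover, each cyclically reduced word of length at least two is hyperbolic.

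The words of even length form a free group on the elements $\sigma_a\sigma_0$ with $a\ne0$. Since $\gamma_a$ acts as $\sigma_a\sigma_0$, we may identify $\Gamma$ with this index two subgroup of $W$. In particular, $\Gamma$ is convex cocompact.

By a *path*, we mean a tuple $\mathbf a=(a_0,\dots,a_k)$ in $A$ with $a_i\ne a_{i+1}$. We set
$$\sigma_{\mathbf a}:=\sigma_{a_0}\cdots\sigma_{a_{k-1}},\qquad D_{\mathbf a}:=\sigma_{\mathbf a}(D_{a_k}),\qquad|\mathbf a|:=\operatorname{diam}D_{\mathbf a}.$$
Each $D_{\mathbf a}$ is a disc centered on $\mathbb R$. Two such discs are disjoint unless one path extends the other. Powers of $\sigma_{\mathbf a}'$ on $D_{a_k}$ are defined using the logarithm that is real on $\mathbb R$.

**Lemma 2.1.**

1. *We have $|\sigma_{\mathbf a}'|\asymp|\mathbf a|$ on $D_{a_k}$.*
2. *If $\mathbf b$ extends $\mathbf a$ by one entry, then $|\mathbf b|\gg_{w,n}|\mathbf a|$.*
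3. *The sum of $|\mathbf a|^{\delta_0}$ over all paths converges. In particular, $\delta\le\delta_0$.*

*Proof.* For $k\ge1$, the pole of the Möbius map $\sigma_{\mathbf a}$ lies in $D_{a_{k-1}}$, at distance at least $w-2$ from $D_{a_k}$. This gives (1). Part (2) follows because $D_{\mathbf b}=\sigma_{\mathbf a}(\sigma_{a_k}D_b)$, where $b$ is the last entry of $\mathbf b$.

By the chain rule, $|\mathbf a|\le2\prod_{i<k}(|a_i-a_{i+1}|-1)^{-2}$. We also have
$$\sum_{0\ne d\in w\mathbb Z}(|d|-1)^{-2\delta_0}\le\frac{2\zeta(2\delta_0)}{(w-1)^{2\delta_0}}<\frac2{w-1}\Big(1+\frac1{2\delta_0-1}\Big)=1.$$
Hence the sum in (3) converges geometrically. For each $k$, the corresponding discs cover the limit set, so $\delta\le\delta_0$. ∎

### 2.3. Transfer operators

For $s\in[1/4,1]$, let $H_s$ be the Hilbert space of holomorphic functions on the unit disc with orthonormal basis
$$e_k(z)=e_k^{(s)}(z):=\big((2s)_k/k!\big)^{1/2}z^k\qquad(k\ge0),$$
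where $(x)_k$ is the rising factorial. We use this basis to identify every $H_s$ with $\ell^2$. By translation, we also regard elements of $H_s$ as functions on any $D_a$. Let $E$ be the orthogonal projection onto $e_0$, and let $R$ be the involution $Rf(z):=f(-z)$.

For $0\ne d\in w\mathbb Z$, define
$$K_{s,d}f(z):=|d|^{-2s}(1+z/d)^{-2s}f\Big(\frac1{d+z}\Big).$$
If $f$ is regarded as a function on $D_b$ and $a\ne b$, then on $D_a$ we have
$$K_{s,a-b}Rf=(\sigma_b')^s\cdot f\circ\sigma_b.\tag{2.2}$$

The binomial theorem gives
$$\langle K_{s,d}e_k,e_j\rangle=(-1)^j\,|d|^{-2s}d^{-j-k}\,c_{jk},\qquad c_{jk}:=\frac{(2s)_{j+k}}{\sqrt{j!\,k!\,(2s)_j(2s)_k}}.$$
These entries are real, and $K_{s,d}^*=K_{s,-d}$. For real $x,y\in[-1,1]$, we obtain
$$\sum_{j,k}\langle K_{s,d}e_k,e_j\rangle\,e_j(x)e_k(y)=|d+x-y|^{-2s},\tag{2.3}$$
where the series converges uniformly on a complex neighborhood of $[-1,1]^2$.

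Since $2s\le2$, we have
$$c_{jk}^2=\frac{(2s+k)_j}{j!}\cdot\frac{(2s+j)_k}{k!}\le4^{j+k+1}.$$
Thus $K_{s,d}$ is of trace class, is norm-continuous in $s$, and satisfies
$$K_{s,d}=|d|^{-2s}E+O(|d|^{-2s-1})\tag{2.4}$$
in operator norm.

Set $\mathcal H:=\ell^2(A)\otimes\ell^2$. Let $K_s$ be the operator on $\mathcal H$ whose $(a,b)$ block is $K_{s,a-b}$ for $a\ne b$ and is zero for $a=b$. It is compact and self-adjoint.

**Lemma 2.2.** *We have $K_s\ge-1/2$ for all $s\in[1/4,1]$, and $\|K_1\|\le1/2$.*

*Proof.* Let $T_s$ be the matrix with off-diagonal entries $|a-b|^{-2s}$ and zero diagonal. By (2.4) and Schur's test, $K_s=T_s\otimes E+O(w^{-2s-1})$, uniformly in $n$.

The sequence $2,1,2^{-2s},3^{-2s},\dots$ is convex and decreases to zero. By Fejér's criterion, its even extension to $\mathbb Z$ is positive-definite. Therefore $T_s\ge-2w^{-2s}$. Since also $\|T_1\|\ll w^{-2}$, both assertions hold for large $w$. ∎

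Let $\rho$ be a unitary representation of $W$ on a Hilbert space $V$. We let $K_s$ act on $\mathcal H\otimes V$ through the first factor, and define the self-adjoint involution
$$J_\rho:=\bigoplus_{a\in A}R\otimes\rho(\sigma_a).$$

For a finite-dimensional unitary representation $\rho$ of $\Gamma$, the twisted Selberg zeta function is
$$Z_\Gamma(s,\rho):=\prod_\gamma\prod_{k\ge0}\det\big(1-\rho(\gamma)e^{-(s+k)\ell(\gamma)}\big).$$
Here $\gamma$ runs over primitive conjugacy classes, and $\ell(\gamma)$ is the translation length. We use the following standard facts.

- The function $Z_\Gamma(s,\rho)$ continues to an entire function. Moreover,
$$Z_{\Gamma(p)}(s)=\prod_\rho Z_\Gamma(s,\rho)^{\dim\rho},\tag{2.5}$$
where $\rho$ runs over the irreducible representations of $\Gamma/\Gamma(p)$ (see [FP]).
- In $\Re s>0$, the zeros of the untwisted zeta function of a convex cocompact surface are its resonances, with multiplicity (see [PP] and [Bo, Ch. 10]).

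**Lemma 2.3.** *Let $\rho$ be a finite-dimensional unitary representation of $W$, and let $s\in[1/4,1]$. If $K_sv=J_\rho v$ for some $v\ne0$, then $Z_\Gamma(s,\rho|_\Gamma)=0$.*

*Proof.* On the direct sum of the $V$-valued Hardy spaces of the discs $D_a$, define
$$(L_sf)_a:=\sum_{b\ne a}(\sigma_b')^s\,\rho(\sigma_b)\,f_b\circ\sigma_b.$$
This is an entire family of trace class operators. The holomorphic fixed point formula [Ru, GLZ] gives
$$\operatorname{tr}L_s^{2m}=\sum_\gamma\operatorname{tr}\rho(\gamma^{-1})\,\frac{e^{-s\ell(\gamma)}}{1-e^{-\ell(\gamma)}},$$
where $\gamma$ runs over the cyclically reduced words of length $2m$.

The nontrivial conjugacy classes of $\Gamma$ correspond to cyclically reduced words of even length modulo even cyclic shifts. If the $k$th power of a primitive class has word length $2m$, then it is represented by $m/k$ words. Expanding logarithms, we obtain $\det(1-L_s^2)=Z_\Gamma(s,\rho|_\Gamma)$ for $\Re s$ large, and hence for all $s$.

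Now set $f:=J_\rho v$. Then $f=K_sJ_\rho f$, which by (2.2) says that $f=L_sf$. This identity shows that each $f_a$ is holomorphic near $\overline{D_a}$. Thus $f$ lies in the Hardy space, and the determinant vanishes. ∎

### 2.4. Weil representations

Let $V_\infty$ be the space of even functions in $L^2(\mathbb R)$. The Fourier transform $F$, with kernel $e(-\xi\eta)$, is a unitary involution of $V_\infty$. Let $M_a$ denote multiplication by $e^{i\pi a\xi^2}$. Since $W$ is a free product, the formula
$$\rho_\infty(\sigma_a):=M_aFM_a^{-1}$$
defines a unitary representation of $W$. The Gaussians $g_\tau(\xi):=e^{i\pi\tau\xi^2}$ satisfy
$$\rho_\infty(\sigma_b)g_\tau=\Big(\frac{\tau-b}i\Big)^{-1/2}g_{\sigma_b\tau}\qquad(\Im\tau>0).\tag{2.6}$$

For an odd prime $p$, let $V_p$ be the space of even functions on $\mathbb F_p$, with counting measure. We define $\rho_p$ by the same formula as $\rho_\infty$. Now $F$ has kernel $p^{-1/2}e(-xy/p)$, and $M_a$ is multiplication by $e((a/2)x^2/p)$. This makes sense because $a$ is even.

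The even Weil representation of $\mathrm{SL}_2(\mathbb F_p)$ is an irreducible representation on $V_p$, of dimension $(p+1)/2$ (see [We, Gé]). In it, $N_a:=\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ acts by $M_a$, and $S:=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ acts by a scalar multiple of $F$. Since $\gamma_a=N_aSN_a^{-1}S^{-1}$, its pullback to $\Gamma$ is $\rho_p|_\Gamma$.

For an even Schwartz function $\phi$, define $P_p\phi\in V_p$ by
$$P_p\phi(x):=p^{-1/4}\sum_{k\equiv x\ (p)}\phi(k/\sqrt p).$$

**Lemma 2.4.** *For even Schwartz functions $\phi,\psi$ and $a\in A$, we have*
$$P_p\rho_\infty(\sigma_a)\phi=\rho_p(\sigma_a)P_p\phi,\qquad\lim_{p\to\infty}\langle P_p\phi,P_p\psi\rangle=\langle\phi,\psi\rangle.$$

*Proof.* The map $P_p$ intertwines the operators $M_a$ by inspection, and the operators $F$ by Poisson summation. We have
$$\langle P_p\phi,P_p\psi\rangle=p^{-1/2}\sum_{k\equiv l\ (p)}\phi(k/\sqrt p)\,\overline{\psi(l/\sqrt p)}.$$
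The terms with $k=l$ form a Riemann sum for $\langle\phi,\psi\rangle$. In each remaining term, one argument has size at least $\sqrt p/2$, so their total tends to zero. ∎

## 3. Statement of the main archimedean result

We abbreviate $J_\infty:=J_{\rho_\infty}$ and $J_p:=J_{\rho_p}$.

**Theorem 3.1.** *Let $n$ be sufficiently large in terms of $w$. There exist $s_0\in(t_0-1/4,\,3/4)$ and $u\in\mathcal H\otimes V_\infty$ such that*
$$\langle(K_{s_0}-J_\infty)u,u\rangle>2\,\|(K_{s_0}-J_\infty)u\|^2.\tag{3.1}$$

*Proof.* See §5. ∎

## 4. Reduction of the proof of Theorem 1.2

### 4.1. A variational criterion

**Lemma 4.1.** *Let $J$ be a self-adjoint involution of a Hilbert space, with $\pm1$-eigenspaces $\mathcal K_\pm$ and orthogonal projections $\Pi_\pm$. Let $(B_s)_{s_0\le s\le1}$ be a norm-continuous family of compact self-adjoint operators. Assume that:*

1. *$\langle B_sy,y\rangle\ge-\|y\|^2/2$ for all $s$ and all $y\in\mathcal K_-$;*
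2. *$\|B_1\|\le1/2$;*
3. *$\langle(B_{s_0}-J)u,u\rangle>2\|\Pi_-(B_{s_0}-J)u\|^2$ for some vector $u$.*

*Then there exist $s\in(s_0,1)$ and $v\ne0$ with $B_sv=Jv$.*

*Proof.* Write $Q_s:=B_s-J$ in blocks with respect to $\mathcal K_+\oplus\mathcal K_-$. By (1), we have $Q_s^{--}\ge1/2$. The Schur complement
$$C_s:=Q_s^{++}-Q_s^{+-}(Q_s^{--})^{-1}Q_s^{-+}$$
is therefore defined. It is self-adjoint and norm-continuous in $s$, and $C_s+1$ is compact. For $x\in\mathcal K_+$, we have
$$\langle C_sx,x\rangle=\min_{y\in\mathcal K_-}\langle Q_s(x+y),x+y\rangle.$$
In particular, $C_1\le-1/2$ by (2).

On the other hand, for every $y\in\mathcal K_-$,
$$\begin{aligned}\langle Q_{s_0}(u+y),u+y\rangle&\ge\langle Q_{s_0}u,u\rangle-2\|\Pi_-Q_{s_0}u\|\,\|y\|+\tfrac12\|y\|^2\\&\ge\langle Q_{s_0}u,u\rangle-2\|\Pi_-Q_{s_0}u\|^2.\end{aligned}$$
By (3), it follows that $\langle C_{s_0}\Pi_+u,\Pi_+u\rangle>0$.

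The top of the spectrum of $C_s$ varies continuously, so it equals zero for some $s\in(s_0,1)$. Since $C_s+1$ is compact, there is then $x\ne0$ with $C_sx=0$. The vector $v:=x-(Q_s^{--})^{-1}Q_s^{-+}x$ satisfies $Q_sv=0$. ∎

### 4.2. Passage to finite level

We now prove Theorem 1.2, assuming Theorem 3.1. Convex cocompactness and the bound for $\delta$ were established in §2.2.

Let $s_0$ and $u$ be as in Theorem 3.1. The inequality (3.1) is strict, so we may assume that $u$ is a finite sum of tensors $x\otimes\phi$, with $x\in\mathcal H$ and $\phi$ an even Schwartz function. The vector $(K_{s_0}-J_\infty)u$ then has the same form.

Set $u_p:=(1\otimes P_p)u$. By the first assertion of Lemma 2.4,
$$(K_{s_0}-J_p)u_p=(1\otimes P_p)(K_{s_0}-J_\infty)u.$$
By the second assertion, (3.1) holds with $(J_p,u_p)$ in place of $(J_\infty,u)$ for all large $p$.

We apply Lemma 4.1 with $B_s=K_s$ and $J=J_p$. Its first two hypotheses hold by Lemma 2.2. Together with Lemma 2.3, it yields a real number
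$$s_p>s_0>\frac14+\frac7{10w}\qquad\text{with}\qquad Z_\Gamma(s_p,\rho_p|_\Gamma)=0.$$

The group $\Gamma$ is non-elementary, hence Zariski dense in $\mathrm{SL}_2$. By strong approximation [MVW], it surjects onto $\mathrm{SL}_2(\mathbb F_p)$ for large $p$. Thus $\rho_p|_\Gamma$ is a nontrivial irreducible representation of $\Gamma/\Gamma(p)$, of dimension $(p+1)/2$. By (2.5), the entire function $Z_{\Gamma(p)}/Z_\Gamma$ vanishes at $s_p$ to order at least $(p+1)/2$. This proves Theorem 1.2.

## 5. Construction of the test vector

### 5.1. Reduction to weight one-half

Set $\varepsilon(d):=e^{i\pi\operatorname{sgn}(d)/4}$. For $t\in[t_0,1]$, let $K_t^\theta$ be the operator on $\mathcal H$ with off-diagonal blocks $\varepsilon(a-b)K_{t,a-b}$ and zero diagonal blocks. It is compact and self-adjoint. We let $R$ and $E$ act on $\mathcal H$ through the factor $\ell^2$.

**Proposition 5.1.** *Let $n$ be sufficiently large in terms of $w$. For each $\lambda\in[1,1.001]$, there exist $t\in(t_0,1)$ and a unit vector $\mu\in\mathcal H$ such that*
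$$K_t^\theta\mu=\lambda R\mu,\qquad\langle R\mu,\mu\rangle\ge1/2.$$

**Proposition 5.2.** *There is a constant $C=C(w,n)$ with the following property. Let $t\in[t_0,1]$ and $\lambda\ge1$, and let $\mu\in\mathcal H$ be a unit vector with $K_t^\theta\mu=\lambda R\mu$. Then there exists $u\in\mathcal H\otimes V_\infty$ such that*
$$K_{t-1/4}\,u=\lambda J_\infty u,\qquad\langle J_\infty u,u\rangle=\langle R\mu,\mu\rangle,\qquad\|u\|\le C.$$

*Proof of Theorem 3.1, assuming these propositions.* Choose $\lambda\in(1,1.001]$ with $\lambda-1<1/(4C^2)$. Apply the two propositions in turn, and set $s_0:=t-1/4$. Then $(K_{s_0}-J_\infty)u=(\lambda-1)J_\infty u$. The left side of (3.1) is at least $(\lambda-1)/2$, while the right side is at most $2C^2(\lambda-1)^2$. ∎

### 5.2. Proof of Proposition 5.1

By (2.4) and Schur's test, we have
$$\|(1-E)K_t^\theta\|\ll w^{-2}\quad(t_0\le t\le1),\qquad\|K_1^\theta\|\ll w^{-2}.\tag{5.1}$$
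We apply Lemma 4.1 on the interval $[t_0,1]$, with $B_t=\lambda^{-1}K_t^\theta$ and $J=R$. The $-1$-eigenspace of $R$ lies in the kernel of $E$, so the first two hypotheses follow from (5.1).

For the third, let $x\in\mathcal H$ be the unit vector whose components all equal $(n+1)^{-1/2}e_0$. Then $Rx=x$. Since $\varepsilon(d)+\varepsilon(-d)=\sqrt2$, we have
$$\langle K_{t_0}^\theta x,x\rangle=\sqrt2\sum_{m=1}^n\Big(1-\frac m{n+1}\Big)(wm)^{-2t_0}.$$
As $n\to\infty$, this tends to
$$\sqrt2\,w^{-2t_0}\zeta(2t_0)\ge\frac{\sqrt2\,w^{-2t_0}}{2t_0-1}=\frac{5\sqrt2}7\,w^{-7/(5w)}.$$
Now $5\sqrt2/7>1.01$. Taking first $w$ and then $n$ large, we may therefore arrange that $\langle K_{t_0}^\theta x,x\rangle\ge1.005$. It follows that $\langle(B_{t_0}-R)x,x\rangle\ge0.003$. On the other hand, $\|\Pi_-(B_{t_0}-R)x\|\ll w^{-2}$ by (5.1). This verifies the third hypothesis.

The lemma gives $t\in(t_0,1)$ and a unit vector $\mu$ with $K_t^\theta\mu=\lambda R\mu$. By (5.1), this equation forces $\|(1-E)\mu\|\ll w^{-2}$. Hence $\langle R\mu,\mu\rangle\ge1/2$. ∎

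## 6. Lifting to the Weil representation

It remains to prove Proposition 5.2. We retain its hypotheses and set $s:=t-1/4$. In this section, implied constants may depend on $w$ and $n$, but not on $t$, $\lambda$ or $\mu$.

### 6.1. Conformal distributions

For $\phi$ bounded and holomorphic on $D_a$, define
$$m_a(\phi):=\langle\phi,\mu_a\rangle_{H_t}.$$
Since $2t\ge1$, the norm of $H_t$ is at most the Hardy norm. Therefore
$$|m_a(\phi)|\le\sup_{D_a}|\phi|.\tag{6.1}$$
Pairing the equation $\lambda R\mu=K_t^\theta\mu$ with $R\phi$, and using (2.2), gives
$$\lambda\,m_b(\phi)=\sum_{a\ne b}\varepsilon(a-b)\,m_a\big((\sigma_b')^t\cdot\phi\circ\sigma_b\big).\tag{6.2}$$

**Lemma 6.1.** *The functional $m_a$ is given by a distribution on $\mathbb R$, supported in $[a-1/4,a+1/4]$, whose norm in the Sobolev space $H^{-1/4}(\mathbb R)$ is $O(1)$.*

*Proof.* Let $0<r\le1$. Let $\mathcal Z(r)$ be the set of paths $\mathbf a$ starting at $a$ such that $|\mathbf a|\le r$ and every proper initial segment of $\mathbf a$ has diameter greater than $r$. The discs $D_{\mathbf a}$ for $\mathbf a\in\mathcal Z(r)$ are disjoint, and they lie within $1/4$ of $a$. By Lemma 2.1,
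$$|\mathbf a|\asymp r\quad(\mathbf a\in\mathcal Z(r)),\qquad\#\mathcal Z(r)\ll r^{-\delta_0}.$$
In particular, the centers $x_{\mathbf a}$ of these discs are separated by distances $\gg r$.

Iterating (6.2), we obtain $m_a=\sum_{\mathbf a\in\mathcal Z(r)}m_{\mathbf a}$, where for $\mathbf a=(a_0,\dots,a_k)$,
$$m_{\mathbf a}(\phi)=c_{\mathbf a}\,m_{a_k}\big((\sigma_{\mathbf a}')^t\cdot\phi\circ\sigma_{\mathbf a}\big),\qquad|c_{\mathbf a}|=\lambda^{-k}\le1.$$
By (6.1) and Lemma 2.1,
$$|m_{\mathbf a}(\phi)|\ll r^{t_0}\sup_{D_{\mathbf a}}|\phi|.\tag{6.3}$$

Consider the entire function $M(\eta):=m_a(e^{i\eta x})$. For complex $\eta$ with $|\eta|\ge1$, we take $r=1/|\eta|$ and obtain
$$|e^{-i\eta a}M(\eta)|\ll|\eta|^{\delta_0}e^{|\Im\eta|/4}.$$
By the Paley–Wiener–Schwartz theorem, $M$ is the Fourier transform of a distribution supported in $[a-1/4,a+1/4]$. This distribution agrees with $m_a$ on polynomials. By Taylor expansion, it then agrees with $m_a$ on all bounded holomorphic functions on $D_a$.

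For real $\eta$ with $|\eta|\le1/r$, we expand about the centers:
$$M(\eta)=\sum_{j\ge0}\frac{(i\eta r)^j}{j!}\sum_{\mathbf a\in\mathcal Z(r)}m_{\mathbf a}\Big(\Big(\frac{x-x_{\mathbf a}}r\Big)^j\Big)e^{i\eta x_{\mathbf a}}.$$
The coefficients of each inner sum are $O(r^{t_0})$ by (6.3), uniformly in $j$. We apply the triangle inequality in $j$, followed by the mean value theorem for exponential sums with separated frequencies [MV]. This gives
$$\int_{|\eta|\le1/r}|M(\eta)|^2\,d\eta\ll r^{-1}\cdot r^{2t_0-\delta_0}.$$
By (2.1), the right side is $r^{-1/2+c}$ for some $c=c(w)>0$. Summing dyadically, we conclude that $\int|M(\eta)|^2(1+|\eta|)^{-1/2}\,d\eta\ll1$. ∎

### 6.2. Definition of the lift

Set $I_a:=[a-1/2,a+1/2]$. For $\phi$ smooth on $I_a$, define the even function
$$U_a(\phi)(\xi):=m_a\big(x\mapsto\phi(x)e^{i\pi x\xi^2}\big).$$
This is the Fourier transform of $\phi m_a$, evaluated at $\eta=\pi\xi^2$. By Lemma 6.1, the distribution $\phi m_a$ has $H^{-1/4}$-norm $O(\|\phi\|_{C^1(I_a)})$. Since its support has bounded length, its Fourier transform obeys the same bound pointwise on $|\eta|\le1$. The measure $d\xi$ is a constant multiple of $\eta^{-1/2}\,d\eta$, so
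$$\|U_a(\phi)\|_{L^2(\mathbb R)}\ll\|\phi\|_{C^1(I_a)}.\tag{6.4}$$

We define $u=(u_a)_{a\in A}$ by
$$u_a:=\sum_{k\ge0}e_k\otimes U_a(e_k^{(s)}).$$
The $C^1(I_a)$-norm of $e_k^{(s)}$ is $O((k+1)^22^{-k})$. Hence $u\in\mathcal H\otimes V_\infty$ and $\|u\|\ll1$, as required.

### 6.3. The eigenvalue equation

Let $a\ne b$. We claim that for $\psi$ smooth on $I_a$,
$$\rho_\infty(\sigma_b)U_a(\psi)=\varepsilon(a-b)\,m_a\big(\psi(x)\,\sigma_b'(x)^{1/4}g_{\sigma_bx}\big),\tag{6.5}$$
where $m_a$ acts in the variable $x$, for each value of $\xi$.

For $r>0$, we have $e^{-\pi r\xi^2}U_a(\psi)=m_a(\psi(x)g_{x+ir})$, and $x\mapsto g_{x+ir}$ is a smooth map into $V_\infty$. By (2.6), applying $\rho_\infty(\sigma_b)$ to this function gives
$$m_a\Big(\psi(x)\Big(\frac{x+ir-b}i\Big)^{-1/2}g_{\sigma_b(x+ir)}\Big).$$
As $r\to0$, this converges in $L^2$ to the left side of (6.5). It also converges pointwise in $\xi$ to the right side, because $((x-b)/i)^{-1/2}=\varepsilon(a-b)\sigma_b'(x)^{1/4}$ on $I_a$. This proves the claim.

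We now apply (6.2) to the function $\phi(x)e^{i\pi x\xi^2}$. Since $t=s+1/4$, the identity (6.5) gives
$$\lambda U_b(\phi)=\rho_\infty(\sigma_b)\sum_{a\ne b}U_a\big((\sigma_b')^s\cdot\phi\circ\sigma_b\big).$$
Take $\phi=e_k^{(s)}$. By (2.2) and the symmetry of the matrix entries,
$$(\sigma_b')^s\cdot e_k^{(s)}\circ\sigma_b=(-1)^k\sum_j\langle K_{s,b-a}e_j,e_k\rangle\,e_j^{(s)}.$$
By (6.4), we may apply $U_a$ term by term. We obtain $\lambda u=J_\infty K_su$, that is,
$$K_su=\lambda J_\infty u.\tag{6.6}$$

### 6.4. Comparison of Hermitian forms

Let $a\ne b$, and let $\phi$ and $\psi$ be real-valued smooth functions on $I_a$ and $I_b$. We insert a factor $e^{-\pi r\xi^2}$ into the inner product below, evaluate the Gaussian integral, and let $r\to0$. Since $m_a$ and $m_b$ have disjoint supports, this gives
$$\langle U_b(\psi),U_a(\phi)\rangle=\varepsilon(b-a)\,(\overline{m_a}\otimes m_b)\big(\phi(x)\psi(y)|x-y|^{-1/2}\big).$$
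Summing by means of (2.3), we obtain
$$\langle K_su,u\rangle=\sum_{a\ne b}\varepsilon(b-a)\,(\overline{m_a}\otimes m_b)\big(|x-y|^{-2s-1/2}\big).$$

We have $2s+1/2=2t$. We expand the kernel using (2.3) again, now with parameter $t$. Since $m_b(e_k^{(t)})=\overline{\langle\mu_b,e_k\rangle}$, the result is
$$\langle K_su,u\rangle=\sum_{a\ne b}\varepsilon(b-a)\langle K_{t,b-a}\mu_a,\mu_b\rangle=\langle K_t^\theta\mu,\mu\rangle=\lambda\langle R\mu,\mu\rangle.$$
By (6.6), it follows that $\langle J_\infty u,u\rangle=\langle R\mu,\mu\rangle$. This completes the proof of Proposition 5.2, and with it the proofs of Theorems 3.1 and 1.2.

## 7. Eigenvalues in dimension three

We now prove Theorem 1.4, and let $\Gamma$ denote the group in its statement. We write points of $\mathbb H^3$ as $P=(z,h)\in\mathbb C\times\mathbb R_{>0}$. Then
$$N_a(z,h)=(z+a,h),\qquad S(z,h)=\frac{(-\bar z,h)}{|z|^2+h^2}.$$

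### 7.1. The critical exponent

The image of $\Gamma$ has index at most two in the isometry group $G$ generated by $S$ and the $N_a$ with $a\in2\mathcal O$. The open unit half-balls centered at the points of $2\mathcal O$ are disjoint. By ping-pong, $G$ is the free product of $\langle S\rangle$ and the group of these translations.

The usual reduction algorithm shows that a fundamental domain for $G$ consists of the points above the Voronoi hexagon of $2\mathcal O$ and outside the unit half-ball. This domain has finitely many sides. It has infinite volume because the unit disc does not cover the hexagon.

Let $|z|\le1$ and $0\ne d\in2\mathcal O$. By the inequality of arithmetic and geometric means,
$$\frac16\sum_{\zeta^6=1}|z+\zeta d|^{-3}\ge|z^6-d^6|^{-1/2}\ge(65/64)^{-1/2}|d|^{-3}.$$
Let $\mathcal D$ be the set of $d\in2\mathcal O$ with $0<|d/2|^2\le7$. Then
$$\sum_{d\in\mathcal D}|z+d|^{-3}\ge\Big(\frac{65}{64}\Big)^{-1/2}\cdot\frac68\big(1+3^{-3/2}+4^{-3/2}+2\cdot7^{-3/2}\big)>1.05.$$
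By continuity, there exist $\sigma>3/2$ and $h_0>0$ such that
$$\sum_{d\in\mathcal D}(|z+d|^2+h^2)^{-\sigma}\ge1\qquad\text{whenever }|z|\le1,\ h\le h_0.$$

Each map $SN_d$ preserves the region $|z|\le1$, $h\le h_0$, and multiplies the height by $(|z+d|^2+h^2)^{-1}$. Set $P_0:=(0,h_0)$. For each $k$, the sum of $h(\gamma P_0)^\sigma$ over all products $\gamma$ of $k$ such maps is thus at least $h_0^\sigma$. These products are distinct, and they satisfy $e^{-d(P_0,\gamma P_0)}\gg_{h_0}h(\gamma P_0)$. Hence the Poincaré series diverges at $\sigma$, and $\delta\ge\sigma>3/2$.

### 7.2. Test vectors

For $P=(z,h)$, define the even Schwartz function
$$g_P(\xi):=\sqrt{2h}\,\exp\big(i\pi\Re(z\xi^2)-\pi h|\xi|^2\big)\qquad(\xi\in\mathbb C).$$
Let $M_a$ be multiplication by $e^{i\pi\Re(a\xi^2)}$, and let $F$ be the Fourier transform with kernel $e(-\Re(\xi\eta))$. Evaluating Gaussian integrals gives
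$$M_ag_P=g_{N_aP},\qquad Fg_P=g_{SP},\qquad\langle g_P,g_{P'}\rangle=\frac1{\cosh(d(P,P')/2)}.$$

Choose $c\in\mathbb C$ with $c^2=2/\sqrt{-3}$. The lattice $c\mathcal O$ is then self-dual for the pairing $\Re(\xi\eta)$. For a prime $p\ge5$, define an even function on $\mathcal O/p$ by
$$\Theta_p(P)(x):=p^{-1/2}\sum_{y\equiv x\ (p)}g_P(cy/\sqrt p).$$

Let $\omega_p$ be the Weil representation of $\mathrm{SL}_2(\mathcal O/p)$ on even functions, attached to the character $\psi(x):=e(\operatorname{tr}(x/\sqrt{-3})/p)$. In it, $N_a$ acts as multiplication by $\psi(ax^2/2)$, and $S$ acts as a scalar multiple of the Fourier transform. The group $\Gamma$ is generated by the elements $N_a$ and $SN_aS^{-1}$ with $a\in2\mathcal O$. The proof of Lemma 2.4 therefore gives
$$\Theta_p(\gamma P)=\omega_p(\gamma)\Theta_p(P)\qquad(\gamma\in\Gamma)$$
and, locally uniformly in $P$ and $P'$,
$$\lim_{p\to\infty}\langle\Theta_p(P),\Theta_p(P')\rangle=\frac1{\cosh(d(P,P')/2)}.\tag{7.1}$$

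A vector fixed by all the $N_a$ is supported at $x=0$. A vector fixed by all the $SN_aS^{-1}$ is constant. Thus $\omega_p$ has no nonzero $\Gamma$-invariant vectors. It follows that the components of an $\omega_p$-equivariant $L^2$-function are functions on $\Gamma(p)\backslash\mathbb H^3$ orthogonal to all pullbacks from $\Gamma\backslash\mathbb H^3$.

### 7.3. Conclusion

Let $\mathcal A_r$ denote averaging over spheres of radius $r$. It is the function of the Laplacian whose value at $\nu(2-\nu)$ is
$$\varphi_\nu(r):=\frac{\sinh((\nu-1)r)}{(\nu-1)\sinh r}.$$
Since $1<s<\delta-1/2$, we may fix $r$ so large that $\varphi_\delta(r)>\cosh(r/2)\,\varphi_s(r)$.

The bottom of the spectrum of $\Gamma\backslash\mathbb H^3$ is $\delta(2-\delta)$ (see [Su]). There is thus a function $f\in C_c(\Gamma\backslash\mathbb H^3)$, of $L^2$-norm one, with
$$\langle\mathcal A_rf,f\rangle>\cosh(r/2)\,\varphi_s(r).$$
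Set $u_p:=f\Theta_p$. By (7.1), as $p\to\infty$,
$$\|u_p\|\to1,\qquad\langle\mathcal A_ru_p,u_p\rangle\to\frac{\langle\mathcal A_rf,f\rangle}{\cosh(r/2)}>\varphi_s(r).$$

If the Laplacian on $\omega_p$-equivariant functions had spectrum contained in $[s(2-s),\infty)$, then $\mathcal A_r$ would have norm at most $\varphi_s(r)$ on that space. For large $p$, it therefore has spectrum below $s(2-s)$. By Lax–Phillips [LP], the spectrum of a geometrically finite quotient of $\mathbb H^3$ in $[0,1)$ consists of finitely many eigenvalues. This proves Theorem 1.4. ∎
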